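\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\HH}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\Syst}{\mathrm{Syst}}
\newcommand{\de}{\partial}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{A uniform structure theorem for geodesic currents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every geodesic current has, up to a bounded factor, the same intersection numbers with simple closed geodesics as a sum of two measured laminations. The bound depends neither on the current nor on the surface, which may have infinite type. For a current with positive systole on a closed surface, the intersection function on all closed curves is bilipschitz, again with an absolute constant, to the length function of a nonpositively curved cone metric. These are uniform versions of theorems of Burger, Iozzi, Parreau and Pozzetti. They apply to Hitchin and maximal representations of every rank, and the first also applies to the boundary points of the length spectrum compactifications.
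\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma=\Gamma\backslash\HH^2$ be a complete oriented hyperbolic surface such that the limit set of $\Gamma$ is all of $\de\HH^2$. This includes all surfaces of finite area, and we allow infinite type. A \emph{geodesic current} is a $\Gamma$-invariant Radon measure $\mu$ on the space of unoriented geodesics of $\HH^2$. It assigns a length $i(\mu,c)$ to every closed geodesic $c$, and the infimum of these lengths is its \emph{systole} $\Syst(\mu)$. The simplest currents are the \emph{measured laminations}, whose support contains no two crossing geodesics. Their leaves are allowed to enter cusps.

For $\Sigma$ of finite area, Burger, Iozzi, Parreau and Pozzetti \cite{BIPP17} cut $\Sigma$ along finitely many geodesics of $\mu$-length zero, so that on each piece $\mu$ vanishes, is a measured lamination, or has positive systole. When the systole is positive they compare $i(\mu,\cdot)$ with hyperbolic length, with constants that depend on $\mu$. The decomposition was extended to geometrically finite surfaces in \cite{BIPP21}, and found independently for compact surfaces by Erlandsson and Mondello \cite{EM}.

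These results are qualitative. They do not say what a current with positive systole looks like, nor how it approaches the other cases. We show that one model describes all currents at once, with a uniformly bounded error.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ with the following property. For every surface $\Sigma$ as above and every geodesic current $\mu$ on $\Sigma$, there are measured laminations $\alpha$ and $\beta$ such that
\[
C^{-1}\,i(\mu,c)\le i(\alpha,c)+i(\beta,c)\le C\,i(\mu,c)
\]
for every simple closed geodesic $c\subset\Sigma$.
\end{thm}

On a closed surface the dichotomy of \cite{BIPP17} becomes the question whether $\alpha$ and $\beta$ cross (Proposition~\ref{prop:dich}). The closest earlier quantitative result that we know is due to Sapir \cite{Sa}, building on Rafi's theorem for quadratic differentials \cite{Ra}. She compares a filling current on a closed surface with a multiple of its length minimizing hyperbolic metric. That comparison holds for simple curves inside one thick component, with constants depending on the genus. Theorem~\ref{thm:main} covers all currents and all simple curves, and its constant is independent of the topology. This independence is what allows us to reach surfaces of infinite type.

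One lamination would not be enough: on a closed surface every measured lamination has zero systole. The restriction to simple curves is also necessary, however many laminations are used. Indeed, let $\mu$ be a figure eight geodesic in a pair of pants inside a closed surface. A lamination that does not cross the three cuffs misses the figure eight, while $i(\mu,\mu)>0$. For arbitrary closed curves a larger class of models works.

\begin{thm}\label{thm:npc}
There is an absolute constant $C$ such that, if $\Sigma$ is closed and $\Syst(\mu)>0$, then $\Sigma$ carries a Euclidean cone metric $X$, with all cone angles at least $2\pi$, whose length function satisfies
\[
C^{-1}\,i(\mu,c)\le \ell_X(c)\le C\,i(\mu,c)
\]
for every closed geodesic $c$.
\end{thm}

\begin{cor}\label{cor:flat}
If $\Sigma$ is closed and $\Syst(\mu)>0$, there is a holomorphic quadratic differential, for some complex structure on $\Sigma$, whose flat length function agrees with $i(\mu,\cdot)$ on simple closed curves up to an absolute factor.
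\end{cor}

Mart\'inez-Granado and Thurston \cite{MGT} have shown that the length function of any Riemannian metric on a closed surface of genus at least two is the intersection function of a current. So Theorem~\ref{thm:npc} and Corollary~\ref{cor:flat} apply to all such metrics, with no assumption on curvature.

For an application to higher rank, let $\Sigma$ be closed. Denote by $e^{x_1}\ge e^{x_2}\ge\dots$ the moduli of the eigenvalues of $\rho(c)$. Put $L_\rho(c)=x_1-x_n$ if $\rho$ is a Hitchin representation into $\mathrm{PSL}(n,\R)$, and $L_\rho(c)=x_1+\dots+x_n$ if $\rho$ is a maximal representation into $\mathrm{Sp}(2n,\R)$. The boundary points of the length spectrum compactification are projective limits of such functions.

\begin{cor}\label{cor:rep}
Let $L$ be some $L_\rho$, or a representative of a boundary point. On simple closed curves $L$ agrees with a sum $i(\alpha,\cdot)+i(\beta,\cdot)$ of two lamination lengths, up to a factor independent of $L$, of $n$ and of the genus. If $L$ has positive systole, then on all closed curves it agrees, up to such a factor, with the length function of a nonpositively curved cone metric.
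\end{cor}

The constants produced by our proofs are very large, and we do not know the best ones.

\subsection{Outline of the paper}
Section~\ref{sec:prelim} introduces a discrete version of the problem. Section~\ref{sec:structure} contains the main idea. By minimizing a suitable functional we find a graph on the surface that carries all lengths up to a bounded factor, and in which every edge between two faces is very short compared with both of them. In Section~\ref{sec:lam} we fill the faces with flat pieces, obtain a quadratic differential, and prove Theorem~\ref{thm:main}. Section~\ref{sec:pos} proves Theorem~\ref{thm:npc} and Corollary~\ref{cor:flat}, and returns to the dichotomy. Corollary~\ref{cor:rep} is deduced in Section~\ref{sec:app}.

\section{Preliminaries on currents and crossing metrics}\label{sec:prelim}

The letter $C$ denotes absolute constants, and $f\asymp g$ means $C^{-1}g\le f\le Cg$. Homotopies of paths fix the endpoints. A \emph{multicurve} is a positively weighted union of disjoint essential simple closed curves.

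Let $\gamma\in\Gamma$ represent the closed geodesic $c$, and let $z\in\de\HH^2$ not be fixed by $\gamma$. Let $B_{\gamma,z}$ be the set of geodesics that cross the axis of $\gamma$ and have an endpoint in $[z,\gamma z)$. Then $i(\mu,c)=\mu(B_{\gamma,z})$; see \cite[\S2]{BIPP17}.

We use the pseudo-distance of \cite[\S4]{BIPP21} in the following form. For a geodesic $g$, let $\chi_g$ be $0$ on one side of $g$, $1/2$ on $g$, and $1$ on the other side. Put
\[
d_\mu(x,y)=\int|\chi_g(x)-\chi_g(y)|\,d\mu(g).
\]
This is $\Gamma$-invariant and additive along geodesics, and $d_\mu(x,\gamma x)=i(\mu,c)$ for $x$ on the axis of $\gamma$. The triangle inequality applied to powers of $\gamma$ gives $d_\mu(x,\gamma x)\ge i(\mu,c)$ for every $x$.

If $\Sigma$ is closed, then $i$ is continuous, the space of projective currents is compact, and weighted closed geodesics are dense \cite{Bo1,Bo2}. Moreover $\Syst(\mu)>0$ if and only if $i(\mu,\nu)>0$ for all currents $\nu\ne0$ \cite[Theorem~4.1]{BIPP17}.

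Let $S$ be a closed oriented surface of genus at least two. A \emph{crossing metric} is a finite graph $m\subset S$ that meets every essential loop; compare the cross-metric surfaces of \cite{CE}. Paths are taken transverse to $m$, avoiding its vertices and with endpoints off $m$. The length $|\omega|$ of a path is its number of crossings with $m$, and $\ell_m(\gamma)$ is the least length in the free homotopy class $\gamma$. The components of $S\smallsetminus m$ are called \emph{cells}.

A graph $G\subset S$ is \emph{cellular} if its faces are discs. Given edge lengths, $\ell_G(\gamma)$ is the least length of an edge loop in the class $\gamma$. If the lengths are positive integers, then $\ell_G=\ell_m$, where $m$ is the dual graph with each edge repeated according to its length. We regard a face $F$ as an abstract closed disc. Each edge contributes two \emph{sides} to the boundaries of the faces, and $P_F$ denotes the perimeter of $F$.

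Here is the discrete form of our results.

\begin{thm}\label{thm:discrete}
Let $m$ be a crossing metric on $S$.
\begin{enumerate}
\item There are multicurves $\alpha,\beta$ with $\ell_m\asymp i(\alpha,\cdot)+i(\beta,\cdot)$ on simple closed curves.
\item There is a Euclidean cone metric $X$, with cone angles at least $2\pi$, such that $\ell_m\asymp\ell_X$ on all closed curves.
\end{enumerate}
\end{thm}

We need three known facts.

(F1) A non-simple curve in general position that is homotopic to a simple one has an embedded monogon or bigon \cite{HS}. Delete the monogon, or exchange the sides of the bigon, and repeat. It follows that a simple class has a simple shortest representative in a crossing metric, and simple nearly shortest representatives in a cone metric.

(F2) A half-translation structure $X$ on $S$ has charts differing by maps $z\mapsto\pm z+\mathrm{const}$, so its cone angles are multiples of $\pi$. If they are all at least $2\pi$, it comes from a holomorphic quadratic differential. Its horizontal and vertical measured laminations then satisfy $\ell_X\le i(\alpha,\cdot)+i(\beta,\cdot)\le\sqrt2\,\ell_X$; see \cite{DLR}.

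(F3) If the vertices of a finite graph of maximal degree at most $\Delta$ are partitioned into classes of size at least $2\Delta$, then one can choose a vertex from each class so that no two are adjacent \cite{Ha}.

\section{Structure of crossing metrics}\label{sec:structure}

\subsection{Removing long annuli}
In this subsection annuli are closed, embedded and essential. An arc in an annulus $A$ is \emph{spanning} if it joins the two boundary circles. The \emph{height} $h(A)$ is the least length of a spanning arc. It equals the distance between the boundary circles of the compact lift of $A$ to the annular cover. We say that a crossing metric has \emph{short annuli} if $h(A)\le3|\de A|$ for every $A$.

\begin{prop}\label{prop:annuli}
For every crossing metric $m$ there are a crossing metric $m'$ with short annuli and a multicurve $\lambda=\sum h_jc_j$ such that $\ell_{m'}(c_j)\le h_j$ and
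\begin{equation}\label{eq:split}
\ell_m\asymp\ell_{m'}+i(\lambda,\cdot)\quad\text{on simple closed curves.}
\end{equation}
\end{prop}

\begin{proof}
Call $h(A)-|\de A|$ the \emph{gain} of $A$. A shortest spanning arc crosses each component of the intersection of an edge with $A$ at most once, so the gain is at most the number of edges of $m$. Hence there is a family $\{A_j\}$ of disjoint, pairwise non-isotopic annuli with maximal total gain. Let $c_j$ be the core of $A_j$ and $h_j$ its height.

Fix $A=A_j$ and drop the index. Let $b^\pm$ be the lengths of the boundary circles $\de^\pm$, let $b=b^++b^-$, and let $a\le b^\pm$ be the least length of a core loop in $A$. By maximality $h\ge b$. Maximality also shows:
\begin{equation}\label{eq:return}
\text{if a simple arc $g\subset A$ cuts off an arc $s\subset\de A$, then }|s|\le2|g|.
\end{equation}
Indeed, replacing $s$ by $g$ lowers the height by at most $|g|$ and the boundary length by $|s|-|g|$.

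\emph{The new metric.} Let $\omega_0$ be a shortest spanning arc. Let $\Theta\subset A$ be the graph formed by $\de A$, a core circle called the \emph{cuff}, and two \emph{stems} joining one point of the cuff to $\de^\pm$, whose union is isotopic to $\omega_0$. Divide $\de^\pm$ into $b^\pm$ edges, each containing one point of $m$. Divide the cuff into $a$ edges and the stems into $b^\pm$ edges. Replace $m\cap A$ by the graph dual to $\Theta$, and write $A'$ for the annulus with these new lengths. Doing this for all $j$ defines $m'$.

Every path in $A'$ can be pushed onto an edge path of $\Theta$ that has the same length and visits the same cells. We deduce the following.

\smallskip
$(*)$ \emph{Let $s$ be an embedded arc in the cuff and $g$ a homotopic path in $S$, or let $s$ be an embedded arc in $\de A'$ and $g$ a homotopic path in $A'$. Then $|g|\ge|s|$, and in the universal cover $s$ lies within distance $|g|-|s|$ of $g$.}
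\smallskip

For if $g$ runs through a whole stem, it must also come back, and $|g|\ge2|s|$. Otherwise its edge path covers $s$. In particular, by removing innermost bigons, we can put disjoint simple loops in minimal position with the cuffs without lengthening them.

\emph{Proof of \eqref{eq:split}.} A spanning arc is homotopic to $u\,\omega_n v$, where $u,v$ are boundary paths with $|u|+|v|\le b$, and $\omega_n$ is $\omega_0$ with $n$ turns inserted. Let $l$ and $l'$ be the least lengths of its homotopy class in $A$ and in $A'$. A loop winding $n$ times splits into simple loops, at least $|n|$ of them essential. So it has length at least $a|n|$, in either metric. Therefore
\begin{gather*}
\max(h,\,a|n|-h-b)\le l\le h+a|n|+b,\\
\max(b,\,a|n|-2b)\le l'\le 2b+a|n|.
\end{gather*}
As $h\ge b$, we get $l\asymp l'+h$.

Let $\gamma$ be a simple class. A simple $m$-shortest representative spans $A_j$ at least $i(c_j,\gamma)$ times. Apply the last estimate to its spanning arcs and \eqref{eq:return} to its other arcs in $A_j$. This gives $\ell_{m'}(\gamma)+i(\lambda,\gamma)\le C\ell_m(\gamma)$.

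Conversely, take a simple $m'$-shortest representative in minimal position with the cuffs. It spans $A_j'$ at most $i(c_j,\gamma)$ times, and by $(*)$ its other arcs in $A_j'$ can be pushed to the boundary at no cost. This gives the opposite inequality. A representative contained in one of the annuli has length at least $a$, and is handled by a shortest core loop.

An essential simple loop of $m'$-length zero spans no $A'_j$, so \eqref{eq:split} rules it out. Thus $m'$ is a crossing metric. Also $\ell_{m'}(c_j)\le a\le h_j$.

\emph{Annuli are short.} Suppose that $h(Y)>3|\de Y|$ in $m'$. If the core of $Y$ crosses some $c_j$, then $\de Y$ spans $A_j'$ and the cuff spans $Y$. Then $h(Y)\le a\le b\le|\de Y|$, which is absurd.

So we can push $\de Y$ off the cuffs, and then push its remaining arcs in the $A'_j$ out of these annuli, one innermost bigon at a time. By $(*)$ each move lowers $h(Y)$ by no more than it lowers $|\de Y|$. We may therefore assume that $\de Y$ misses every $\de A_j'$. If $Y$ is isotopic to no $A_j$, it is disjoint from all of them and has positive gain for $m$, contradicting maximality.

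Let then $Y$ be isotopic to $A=A_j$, and let $\gamma$ be a component of $\de Y$. We claim that $|\gamma|\ge a$ and that, in the annular cover, $\gamma$ comes within distance $2|\gamma|$ of the cuff. If $\gamma\subset A'$, this holds because its edge path covers one of the three circles of $\Theta$. Otherwise $\gamma$ and, say, $\de^+$ bound an annulus outside $A$, of height $t$. Adding it to $A$ cannot increase the gain, so $|\gamma|\ge t+b^+$, and the claim follows. Hence $h(Y)\le2|\de Y|+a\le3|\de Y|$, a contradiction.
\end{proof}

\subsection{Round discs}
Let $D$ be a disc in which lengths count crossings with a finite graph. Write $d$ for the distance in $D$ and $d_\de$ for the distance along $\de D$. A \emph{chord} is a path in $D$ with endpoints on $\de D$. We call $D$ \emph{$K$-round} if $d_\de\le Kd$ on $\de D$. The goal of this subsection is to cut $D$ into round discs cheaply. This is in the spirit of Jones's decomposition of rectifiable planar domains into Lipschitz domains \cite{Jo}.

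\begin{lem}\label{lem:leaf}
Let $L\ge2$ and $|\de D|>0$. There is a simple chord $\sigma'$ cutting off a $(3L+2)$-round disc $D'$ such that the arc $B'=D'\cap\de D$ satisfies $|B'|>L|\sigma'|/3$.
\end{lem}

\begin{proof}
Call a boundary arc \emph{bad} if its length exceeds $L$ times the distance between its endpoints. The complement of a tiny interval is bad. Let $B$ be a bad arc of least length, with endpoints $x,y$. Let $\sigma$ be a simple shortest chord from $x$ to $y$, and put $s=|\sigma|$. Call $u\in\sigma$ \emph{pinched} if
\[
d(u,B)<\tfrac12\min\{d(u,x),d(u,y)\}.
\]
If no point is pinched, put $\sigma'=\sigma$ and $B'=B$.

Otherwise choose a pinched point $z$ for which this minimum is least, say with $t=d(z,x)\le s/2$. Let $\tau$ be a shortest path from $z$ to $B$, of length $k<t/2$, ending at $w$. As $\sigma$ is shortest, we may take $\tau$ simple and with interior strictly between $\sigma$ and $B$. Put $\sigma'=\sigma[x,z]\cup\tau$ and $B'=B[x,w]$. We have $d(w,x)\ge t-k>0$ and $d(w,y)\ge s-t-k>0$. So $B'$ and $B[w,y]$ are shorter than $B$, and are not bad. Hence
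\[
|B'|>Ls-L(k+s-t)>Lt/2>L|\sigma'|/3.
\]

It remains to bound the distance $d'$ along $\de D'$ in terms of $d$. There are three cases.

Let $p,p'\in B'$. Then $d'(p,p')\le Ld(p,p')$ by minimality of $B$, unless the arc between them has length $|B|$. In that case $\sigma'=\sigma$, and going round through $\sigma$ gives $d'(p,p')\le s=d(p,p')$.

Let $u\in\sigma'$ and $p\in B'$. Let $r$ be the distance along $\sigma'$ from $u$ to the nearer end. Then $r\le2d(u,B)$, because $u$ is not pinched, or lies on $\tau$, or is at distance zero from $z$. Passing through that end,
\[
d'(u,p)\le r+L(r+d(u,p))\le(3L+2)\,d(u,p).
\]

Finally let $u,u'\in\sigma'$. Since $\sigma$ and $\tau$ are shortest paths, we may assume that $u\in\sigma$, $t'=d(u,x)<t$ and $u'\in\tau$. Put $r=d(z,u')$ and $\delta=d(u,u')$. As $u$ is not pinched, $t'/2\le\delta+k-r$, so $r<\delta+(t-t')/2$. Also $t-t'\le\delta+r$. Thus $t-t'<4\delta$ and $r<3\delta$, and $d'(u,u')\le7\delta$.
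\end{proof}

Fix an integer $\Lambda\ge5$ and put $K_0=18\Lambda+11$.

\begin{cor}\label{cor:cut}
The disc $D$ can be subdivided into $K_0$-round discs by arcs of total length at most $|\de D|/(2\Lambda)$.
\end{cor}

\begin{proof}
Apply Lemma~\ref{lem:leaf} with $L=6\Lambda+3$ repeatedly to the remaining disc. Each step lowers its perimeter by more than $2\Lambda|\sigma'|$, and a disc of perimeter zero is round.
\end{proof}

\subsection{A decomposition theorem}

\begin{thm}\label{thm:graph}
For every crossing metric $m$ there is a trivalent cellular graph $G\subset S$, with positive edge lengths, such that:
\begin{enumerate}
\item $\ell_m\le\ell_G\le200\Lambda\,\ell_m$ on all closed curves;
\item if an edge $e$ separates a face $F$ from a different face, then $|e|\le2P_F/\Lambda$;
\item if $m$ has short annuli and both sides of $e$ belong to $F$, then $P_F-2|e|\ge P_F/20$.
\end{enumerate}
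\end{thm}

\begin{proof}
Consider cellular graphs $G$ transverse to $m$, with lengths measured by $m$. Let $F$ be a face and $Z$ a set of points of $m$ on $\de F$. Let $d_Z(x,y)$ be the smaller of the numbers of points of $Z$ on the two boundary arcs from $x$ to $y$. Call $Z$ \emph{admissible} if $d_Z\le K_0d$ on $\de F$, where $d$ is the distance in $F$. Let $W(F)$ be the largest cardinality of an admissible set. Then $0\le W(F)\le P_F$, and $W(F)=P_F$ if $F$ is $K_0$-round. Define
\[
\Phi(G)=\Lambda|G|-\sum_FW(F),
\]
where $|G|$ is the total length. This is a nonnegative integer. Choose $G$ minimizing $\Phi$ and, subject to this, with fewest edges.

\emph{Deleting an edge.} Let $e$ separate distinct faces $F$ and $F'$. Take an optimal set for $F'$ and discard its points on $e$, obtaining $Z$. In the merged face, $d_Z$ vanishes on the part of the boundary coming from $F$. Cutting a chord at its crossings with $e$, we see that $Z$ is admissible there. So deleting $e$ changes $\Phi$ by at most $-\Lambda|e|+P_F+|e|$. Therefore
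\begin{equation}\label{eq:slack}
(\Lambda-1)|e|\le P_F .
\end{equation}
The same argument shows that deleting a pendant edge $e$ changes $\Phi$ by at most $(2-\Lambda)|e|$. As the number of edges is minimal, all vertices have degree at least three. Likewise every face has positive perimeter: a face of perimeter zero could be merged with a neighbour, and it cannot be the only face since $\ell_m>0$.

\emph{Adding a chord.} Let $\sigma$ be a simple chord of a face $F$, with an endpoint $x$, and let $Z$ be optimal for $F$. One of the two boundary arcs determined by $\sigma$, say $I$, contains at most $K_0|\sigma|$ points of $Z$. Add $\sigma$ to $G$, and subdivide the disc bounded by $I\cup\sigma$ as in Corollary~\ref{cor:cut}. The resulting round faces contribute at least $|I|+|\sigma|$ to $\sum W$.

Let $F_1$ be the face on the other side of $\sigma$. Remove from $Z$ the first $K_0|\sigma|$ points in each direction from $x$, obtaining $Z_1$. This set misses $I$, and it is admissible for $F_1$. Indeed $d_{Z_1}\le d_Z$, and for $z\in\sigma$ and $y\in\de F\smallsetminus I$ we have
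\[
d_{Z_1}(y,z)=\max\{0,\,d_Z(y,x)-K_0|\sigma|\}\le K_0\,d(y,z).
\]
Altogether $\Phi$ changes by at most
\[
\Lambda|\sigma|+\tfrac12(|I|+|\sigma|)-(|I|+|\sigma|)+2K_0|\sigma|.
\]
By minimality $|I|\le K|\sigma|$, where $K=2\Lambda+4K_0<100\Lambda$. So every face is $K$-round. Cutting a closed curve into chords of faces gives $\ell_m\le\ell_G\le K\ell_m$.

\emph{Moving an edge.} Suppose that $m$ has short annuli and that both sides of $e$ belong to $F$. Then $F\cup e$ is an annulus of boundary length $b=P_F-2|e|$. If it is essential, replace $e$ by a spanning arc of length at most $3b$. This changes $\Phi$ by at most $\Lambda(3b-|e|)+P_F$. Hence $|e|\le3b+P_F/5$, and $b\ge3P_F/35$.

If the core of the annulus bounds a disc, delete $e$ and the part $G_1$ of $G$ inside that disc. This changes $\Phi$ by at most $-\Lambda|e|-\Lambda|G_1|+P_F+2|G_1|$. Hence $|e|\le P_F/5$, and $b\ge3P_F/5$.

Finally, split the vertices of higher degree with edges of length zero, and add a tiny positive number to every edge length. The inequalities just obtained leave room for this in (2) and (3). Cycles of length zero are contractible, so $\ell_G$ at most doubles.
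\end{proof}

\subsection{Regular and special regions}\label{subsec:regions}
From now on
\[
N=12000,\qquad\delta=\frac1{100N},\qquad\Lambda=10^{11},
\]
so that $2(N+1)/\Lambda\le\delta$. Let $G$ be given by Theorem~\ref{thm:graph}. Call an edge of a face $F$ \emph{long} if its length exceeds $\delta P_F$. Both its sides then belong to $F$. Call $F$ \emph{regular} if
\[
\sum_{e\text{ side of }F}\min\{|e|,\delta P_F\}\ge N\delta P_F,
\]
and \emph{special} otherwise. A special face has fewer than $N$ long sides, and its other sides have total length less than $P_F/100$.

Delete the long edges of the special faces. Then repeatedly delete pendant edges and isolated vertices, and finally suppress the vertices of degree two. The result $G^-$ is a possibly empty union of trivalent graphs and circles. If two edges at a trivalent vertex are deleted, all three corners belong to one face. So every deleted edge has both sides in one special face. The completed components of $S\smallsetminus G^-$, which we call \emph{regions}, thus correspond to the faces of $G$. In each regular face $F$, shorten the long edges to $\delta P_F$. In each special face $F$, give all deleted edges the length $P_F$.

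\begin{prop}\label{prop:regions}
These changes alter $\ell_G$ by a bounded factor. Moreover:
\begin{enumerate}
\item A regular region is a disc, and each of its sides in $G^-$ has length at most $1/N$ of its perimeter. It borders no circle component of $G^-$.
\item In a special region $Y$ the deleted edges form a graph $H$, all of whose edges have the same length $P\ge100|\de Y|$. The complement of $\de Y\cup H$ is a disc, and the pair $(Y,H)$ has one of finitely many topological types, from a list independent of $S$.
\item For special $Y$, either $\chi(Y)<0$, or $Y$ is an annulus and $H$ is one spanning edge. The second case does not occur if $m$ has short annuli.
\end{enumerate}
\end{prop}

\begin{proof}
Let $Y$ be special, and let $V>0$ be the number of vertices of the trivalent graph $\de Y\cup H$. It has one face, so $\chi(Y)=1-V/2$. Fewer than $N/2$ long edges were deleted, so $\chi(Y)\ge1-N/2$ and $V\le N$. This gives (2). If $V=2$, then $Y$ is an annulus and $H$ is one edge $e$. For the original lengths $P_F-2|e|<P_F/100$, so Theorem~\ref{thm:graph}(3) gives (3).

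An edge or circle of $G^-$ between a regular face $F$ and a special face contains at most $N$ suppressed vertices. Its length is therefore at most $(N+1)\cdot2P_F/\Lambda\le\delta P_F$. No other side of $F$ contains suppressed vertices. The new perimeter is at least $N\delta P_F$, and (1) follows.

The lengths of long edges change by a factor at most $1/\delta$. The other edges of $H$ form trees of bounded size, each attached to $G^-$ in at most one point. In a reduced edge loop, every run of such edges is therefore adjacent to a long edge of $H$. This proves the first assertion.
\end{proof}

\section{From graphs to laminations}\label{sec:lam}

We keep the notation of \S\ref{subsec:regions}, with the new lengths.

\subsection{Regular regions}\label{subsec:hex}
Let $F$ be a regular region of perimeter $P$. Call a side $e$ \emph{good} if every side $e'$ of $F$ satisfies
\begin{equation}\label{eq:good}
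|e'|\le2\bigl(|e|+d_\de(e,e')\bigr).
\end{equation}
Given $p\in\de F$, choose $e$ maximizing $|e|-\frac12d_\de(p,\text{midpoint of }e)$. Then
\[
|e'|\le|e|+\tfrac12\bigl(\tfrac12|e|+d_\de(e,e')+\tfrac12|e'|\bigr)
\]
for all $e'$, so $e$ is good. The maximum is positive, so $e$ lies within $2.5P/N$ of $p$. Hence every boundary arc of length $P/100$ contains $20$ good sides.

In each regular region take six such arcs, centred at equally spaced points. Say that two sides conflict if their edges coincide or share a vertex. A side conflicts with at most nine others. By (F3) we can select one good side in each arc so that \emph{the selected edges are pairwise disjoint}.

Choose an endpoint of each selected side and call it a \emph{corner} of $F$. The six arcs between consecutive corners have lengths $a_j$ with $|a_j-P/6|\le P/100$, where $j\in\mathbb Z/6$. Put
\[
x_j=\tfrac12(a_{j-1}+a_{j+1}-a_{j+3}).
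\]
Then $x_j\ge P/15$ and $a_j=x_{j-1}+x_{j+1}$. Glue six rectangles of sizes $x_j\times x_{j+1}$ cyclically round a common vertex. We obtain a right-angled hexagon with side lengths $a_j$ and one cone point, of angle $3\pi$. It has a half-translation structure in which its sides are alternately horizontal and vertical. This is the \emph{model} of $F$. The distance between two of its boundary points is comparable to their distance along the boundary.

\subsection{Special regions}
Let $Y$ be special, with boundary circles $\de_j$ of lengths $b_j$. We look for Euclidean cone metrics on $Y$ that induce the given lengths on $\de Y$ and have two properties.
\begin{itemize}
\item[(M1)] The inclusion of $\de Y\cup H$ is homotopic, relative to $\de Y$, to a $C$-Lipschitz map.
\item[(M2)] Every loop, and every path with endpoints on $\de Y$, is homotopic to one in the graph $\de Y\cup H$ that is at most $C$ times as long.
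\end{itemize}

\begin{lem}\label{lem:special}
Suppose that $\chi(Y)<0$.
\begin{enumerate}
\item There is a metric satisfying {\rm(M1)} and {\rm(M2)} whose interior angles are at least $2\pi$ and whose boundary angles are at least $\pi$. Each $\de_j$ has a point with angle at least $3\pi/2$.
\item There is a half-translation structure, with interior angles at least $2\pi$, in which each $\de_j$ bounds a horizontal cylinder of height at least $b_j$. It satisfies {\rm(M1)}, and it satisfies {\rm(M2)} for simple arcs and simple loops.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Collapse each $\de_j$ to a point $p_j$, obtaining a closed surface $\hat Y$. If $Y$ is not a pair of pants, $\hat Y$ has a half-translation structure with angles less than $2\pi$ only at the $p_j$: use an abelian differential in positive genus and a pillowcase in genus zero. For a pair of pants, use the double of an equilateral triangle with vertices $p_j$.

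We make the following choices once for each of the finitely many types $(Y,H)$.
\begin{itemize}
\item Such a metric, in which the unit discs $D_j$ about the $p_j$ are disjoint cones.
\item An identification of $Y_0=\hat Y\smallsetminus\bigcup\mathring D_j$ with the complement of a collar of $\de Y$ that $H$ crosses in disjoint spanning arcs. We take $H_0=H\cap Y_0$ piecewise linear.
\item A small Euclidean disc $D\subset Y_0\smallsetminus H_0$ and a Lipschitz retraction $r\colon Y_0\smallsetminus\mathring D\to\de Y_0\cup H_0$.
\end{itemize}
Now scale the metric by $P$.

Open a hole of perimeter $b_j$ in $D_j$, and call the resulting annulus $U_j$. In the half-translation case, cut a horizontal slit of length $b_j/2$ starting at $p_j$. The boundary angles at its ends are $2\pi$ and at least $\pi$. In the case of a pair of pants, remove the disc about $p_j$ bounded by a geodesic loop of length $b_j$. The boundary angle at its base point is $5\pi/3$. In both cases the boundary is locally convex, so the nearest point projection $\pi_j\colon U_j\to\de_j$ is $1$-Lipschitz.

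Identify $U_j$ with the corresponding collar in $Y$, isometrically on $\de_j$. After composing with a Dehn twist, we may assume that one arc of $H\cap U_j$ is homotopic to a segment $[x,\pi_j(x)]$ followed by less than one turn round $\de_j$. The other arcs are disjoint from it, so they need at most two turns. This gives (M1).

Define $\psi\colon\de Y_0\cup H_0\to\de Y\cup H$ as follows. On $\de D_j$ it is $\pi_j$. It maps each edge of $H_0$ at constant speed onto the corresponding edge of $H$, extended by the boundary paths just found. These images have length at most $CP$, so $\psi$ is $C$-Lipschitz. The maps $\pi_j$ and $\psi\circ r$ combine to a $C$-Lipschitz map $Y\smallsetminus\mathring D\to\de Y\cup H$, homotopic to the inclusion relative to $\de Y$. Any path can be pushed off $\mathring D$ at the cost of a factor $\pi/2$. This gives (M2).

(2) If $Y$ is not a pair of pants, attach to each slit a horizontal cylinder of circumference and height $b_j$. Properties (M1) and (M2) persist.

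Let $Y$ be a pair of pants. There is a planar metric graph whose three faces have perimeters $b_1,b_2,b_3$. It is a theta graph, a figure eight or a dumbbell, according to the triangle inequalities. Glue three horizontal cylinders of height $P$ along this spine. The cone angles are $3\pi$ or $4\pi$.

This surface has three disjoint seams, joining the boundary circles in pairs, of length at most $CP$. In $Y$ choose seams meeting $H$ a bounded number of times. Identify the two surfaces so that the seams correspond, up to sliding their endpoints less than one turn. Pushing $H$ onto the seams and $\de Y$ gives (M1). Conversely, each seam is homotopic to a path of length at most $CP$ in $\de Y\cup H$.

In the universal cover, collapse the cylinders onto the spine, which is a tree. This map is $1$-Lipschitz and isometric on each boundary line. This proves (M2) for boundary parallel arcs and loops. Any other simple arc $\omega$ has length at least $2P$. It is homotopic to $u\,\omega_0v$, where $u,v$ are reduced boundary paths and $\omega_0$ is one of the six standard simple arcs. The class of $\omega_0$ has length at most $CP$ both in the flat metric and in the graph. Two distinct boundary lines share at most one edge of the tree, so
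\[
|u|,\,|v|\le|\omega|+|\omega_0|+P\le C|\omega|.
\]
This proves (M2) for $\omega$.
\end{proof}

\subsection{Gluing}

\begin{prop}\label{prop:flat}
If $m$ has short annuli, there is a half-translation structure $X$ on $S$, with cone angles at least $2\pi$, such that $\ell_X\asymp\ell_m$ on simple closed curves.
\end{prop}

\begin{proof}
No special region is an annulus. Give the special regions the structures of Lemma~\ref{lem:special}(2), so that all their sides are horizontal. In each regular region, declare the six arcs between the selected sides to be alternately horizontal and vertical. Give each selected side the type of the other side of its edge, which is not selected. Put the corner at the endpoint where the type changes, and use the hexagonal model.

Call an edge of $G^-$ \emph{matched} if its two sides have the same type. All selected edges are matched. Along a matched edge we glue the models isometrically. Along any other edge $e$, we first remove from both models the right isosceles triangle with hypotenuse $e$, and then glue along the legs. Since one side of $e$ was horizontal and the other vertical, corresponding legs are parallel. So the gluing maps have the form $z\mapsto\pm z+\mathrm{const}$. The apex becomes a cone point of angle $3\pi$.

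We check that the triangles are harmless. In a special region they lie in the lower halves of the boundary cylinders. Their removal changes the region by a $C$-bilipschitz map, which stretches vertical segments.

In a hexagon of perimeter $P$ the triangles have size at most $P/N$. Near a corner, use coordinates in the quadrant $x,y\ge0$ such that the selected side is $[0,s]$ on the $x$-axis. No triangle is removed from this side. By \eqref{eq:good}, every other side $[u,u']$ on that axis has $u'\le3u$, so its triangle lies in $\{y\le x/2\}$. The triangles on the $y$-axis lie in $\{y\ge x\}$. Thus the triangles have disjoint interiors. The new boundary consists of six $1$-Lipschitz graphs, and consecutive ones are separated near their common corner by a wedge of definite angle. It follows that the distance between two boundary points is still comparable to their distance along the boundary.

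We obtain a half-translation structure $X$. Consider a vertex of $G^-$. Each unmatched edge ending there lowers the total angle by $\pi/2$. If the vertex is not a corner, the angle is at least $3\pi-3\pi/2$. Otherwise it is a corner of exactly one hexagon, and one of its edges is matched, so the angle is at least $5\pi/2-\pi$. In both cases the angle is a multiple of $\pi$ and at least $3\pi/2$. So it is at least $2\pi$.

The edges of $G^-$ are lengthened by a factor at most $\sqrt2$, so (M1) gives $\ell_X\le C\ell_G$. Conversely, take a simple nearly shortest representative in $X$ of a simple class. Cut it along $G^-$, and push each piece into $G$, using (M2) or the estimate for hexagons. This gives $\ell_G\le C\ell_X$. Finally $\ell_G\asymp\ell_m$ by Theorem~\ref{thm:graph} and Proposition~\ref{prop:regions}.
\end{proof}

\subsection{Restoring the annuli}
We now absorb the multicurve $\lambda$ by twisting. The twisting numbers used here are those of Minsky \cite{Mi}.

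\begin{lem}\label{lem:twist}
Let $\alpha$, $\beta$ and $\lambda=\sum h_jc_j$ be multicurves. Put $a_j=\min\{i(\alpha,c_j),i(\beta,c_j)\}$, and suppose that $0<32a_j\le h_j$. Then there are multicurves $\alpha',\beta'$ such that, on simple closed curves,
\[
i(\alpha',\cdot)+i(\beta',\cdot)\asymp i(\alpha,\cdot)+i(\beta,\cdot)+i(\lambda,\cdot).
\]
\end{lem}

\begin{proof}
Fix a hyperbolic metric and make all curves geodesic. Let $c=c_j$ have length $l$. At a point where a geodesic crosses $c$, lift both to $\HH^2$ and project the two ends of the geodesic to the lift of $c$. The \emph{twist} $t$ of the crossing is the signed distance from the left projection to the right one, divided by $l$.

The standard collars of the $c_j$ are disjoint, and their width $w$ satisfies $\coth w=\cosh(l/2)$. In Fermi coordinates $(u,\rho)$ a crossing geodesic has the equation $\tanh\rho=\mathrm{const}\cdot\sinh u$. So each of its rays outside the lifted collar projects to a segment of length at most $\log\coth w\le l/2$. Consequently, two arcs crossing the collar with twists $t,t'$ meet there at least $|t-t'|-3$ times. In particular, all twists of $\alpha$ at $c$ are within $3$ of one of them, $t_\alpha$. Define $t_\beta$ likewise.

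A multitwist $\prod T_{c_k}^{n_k}$ changes twists at $c_j$ by $n_j$, up to an error of $2$, with a suitable sign convention. Indeed, take its lift that is the identity on the complementary piece adjacent to the axis on the left. On the left boundary arc, identified with $\R$ by projection, this lift commutes with translation by $l$ and has a fixed point. So it moves points by less than $l$. The same holds on the right arc after composing with a translation by $-n_jl$.

For each $j$, take the one of $\alpha,\beta$ that realizes $a_j$. Twist it $n_j=\lceil h_j/a_j\rceil$ times about $c_j$, in the direction that increases $|t_\alpha-t_\beta|$. Call the results $\alpha',\beta'$. Every twist of $\alpha'$ at $c_j$ differs from every twist of $\beta'$ by at least $n_j-10$. So every arc of a simple geodesic $\gamma$ that crosses this collar meets $\alpha'$ and $\beta'$ there with total weight at least $a_j(n_j-16)\ge h_j/2$.

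Write $f=i(\alpha,\gamma)+i(\beta,\gamma)$ and $f'=i(\alpha',\gamma)+i(\beta',\gamma)$. We have shown that $f'\ge i(\lambda,\gamma)/2$. Performing the twists in thin annuli also gives
\[
|f'-f|\le\sum n_ja_j\,i(c_j,\gamma)\le2\,i(\lambda,\gamma).
\]
The two inequalities prove the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:discrete}(1)]
Take $m'$ and $\lambda$ from Proposition~\ref{prop:annuli}. By Proposition~\ref{prop:flat} and (F2), there are measured laminations with $\ell_{m'}\asymp i(\alpha,\cdot)+i(\beta,\cdot)$ on simple curves. Their sum has positive intersection with every nonzero lamination. By compactness of the space of projective laminations, we may replace them by nearby multicurves that cross every $c_j$. Then $i(\alpha,c_j)\le C\ell_{m'}(c_j)\le Ch_j$. Apply Lemma~\ref{lem:twist} to $32C\lambda$ and use \eqref{eq:split}.
\end{proof}

\subsection{Completion of the proof of Theorem~\ref{thm:main}}
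The thrice punctured sphere has no simple closed geodesics, so we exclude it. The surface $\Sigma$ has a locally finite geodesic pants decomposition \cite{AR,BS}. It is therefore exhausted by connected subsurfaces $\Sigma_n$ of finite area with geodesic boundary. Their fundamental groups $\Gamma_n$ increase to $\Gamma$. Enumerate the simple closed geodesics $c_1,c_2,\dots$, and arrange that $c_1,\dots,c_n\subset\Sigma_n$.

Let $Z_n$ be $\Sigma_n$ with small cusp neighbourhoods removed. Cap each boundary circle with a one-holed torus, obtaining a closed surface $S_n$. Triangulate $S_n$ so that $\de Z_n$ and $c_1,\dots,c_n$ lie in the one-skeleton. Give an edge in $Z_n$ the $d_\mu$-distance between the endpoints of a lift to $\HH^2$. Give all other edges a length greater than $\max_{k\le n}i(\mu,c_k)$. By \S\ref{sec:prelim}, the shortest edge loop homotopic to $c_k$ has length $i(\mu,c_k)$ for $k\le n$.

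Round the lengths up to positive multiples of a small unit, and apply Theorem~\ref{thm:discrete}(1) to the dual graph. After rescaling we get multicurves $\alpha_n,\beta_n$ on $S_n$ with
\begin{equation}\label{eq:approx}
C^{-1}i(\mu,c_k)\le i(\alpha_n,c_k)+i(\beta_n,c_k)\le C\bigl(i(\mu,c_k)+1/n\bigr)\qquad(k\le n).
\end{equation}

Put $\alpha_n$ in minimal position with $\de Z_n$, intersect it with $Z_n$, and discard the components that encircle a cusp. Realize the remaining curves and arcs by disjoint complete geodesics in $\Gamma_n\backslash\HH^2$, the arcs running into cusps or leaving the convex core orthogonally. Lifting gives a $\Gamma_n$-invariant Radon measure $\tilde\alpha_n$ on pairwise non-crossing geodesics. If $\gamma\in\Gamma$ represents $c_k$, then $\tilde\alpha_n(B_{\gamma,z})=i(\alpha_n,c_k)$ for large $n$.

Every geodesic of $\HH^2$ crosses the axis of such a $\gamma$. Indeed, for large $n$ finitely many simple closed geodesics cut $\Sigma_n$ into discs, once punctured discs and boundary annuli, none of which contains a complete geodesic in its interior. So every compact set of geodesics is covered by finitely many sets $B_{\gamma,z}$, and by \eqref{eq:approx} the $\tilde\alpha_n$ are locally uniformly bounded. A subsequence converges to a $\Gamma$-invariant Radon measure $\alpha$. Crossing is an open condition, so $\alpha$ is a measured lamination. Define $\beta$ in the same way, along a further subsequence.

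The set $B_{\gamma,z}$ is relatively compact. The geodesics joining a fixed point of $\gamma$ to $[z,\gamma z)$ have $\alpha$-measure zero, because infinitely many disjoint translates of this set lie in a compact set. Hence the boundary of $B_{\gamma,z}$ is $\alpha$-null for all but countably many $z$. It follows that $i(\alpha_n,c_k)\to i(\alpha,c_k)$, and likewise for $\beta$. Passing to the limit in \eqref{eq:approx} proves the theorem.\qed

\section{Currents with positive systole}\label{sec:pos}

\begin{proof}[Proof of Theorem~\ref{thm:discrete}(2)]
Apply Theorem~\ref{thm:graph} and Proposition~\ref{prop:regions} to $m$ itself. Use the hexagons of \S\ref{subsec:hex} for the regular regions, and Lemma~\ref{lem:special}(1) for the special regions with $\chi<0$.

The annular regions, joined along circle components of $G^-$, form maximal chains. No chain closes up, since $S$ is not a torus. Consider a chain with successive circles $O_0,\dots,O_n$ of lengths $b_0,\dots,b_n$, joined by edges of lengths $P_k\ge100(b_{k-1}+b_k)$.

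Mark a point on each of $O_0$ and $O_n$, namely a vertex of $G^-$ if there is one. Otherwise that circle borders a special region with $\chi<0$, and we mark a point where its angle is at least $3\pi/2$. Slide the ends of the joining edges by less than one turn, so that these edges form a path between the marks. This changes $\ell_G$ by a bounded factor.

Put $t_k=P_1+\dots+P_k$, and let $\phi$ be the largest convex function on $[0,t_n]$ with $\phi(t_k)\le b_k$ for all $k$. Then $\phi(0)=b_0$, $\phi(t_n)=b_n$ and $|\phi'|\le1/100$. Our model for the chain is the polygon
\[
\{(x,t):0\le t\le t_n,\ |x|\le\phi(t)/2\}
\]
with $(\phi(t)/2,t)$ glued to $(-\phi(t)/2,t)$. The line of gluing represents the path between the marks. By convexity of $\phi$ the interior angles are at least $2\pi$. The boundary is straight except at the marks, where the angle is at least $\pi-1/100$. The metric is $2$-bilipschitz to $dt^2+\phi(t)^2d\theta^2$, where $\theta=x/\phi(t)\in\R/\mathbb Z$.

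Mapping $O_k$ to the level $t_k$ proves (M1) for the graph formed by the circles and the joining edges. For (M2), consider a path from $O_0$ to $O_0$ along which $\theta$ changes by $\pm\vartheta$, with $\vartheta\ge0$. Up to a bounded factor its length is at least
\[
\min_t\bigl(t+\vartheta\phi(t)\bigr)=\min_k(t_k+\vartheta b_k).
\]
If the minimum is attained at $k=0$, use the homotopic path in $O_0$. Otherwise go up to $O_k$, wind there and come back. This costs at most $2t_k+(\vartheta+2)b_k+2b_0\le C(t_k+\vartheta b_k)$. The same applies to $O_n$. A spanning path has length at least $C^{-1}(t_n+\vartheta\min b_k)$, and a loop has length at least $C^{-1}\vartheta\min b_k$. Both are matched by winding round the shortest $O_k$.

Glue all the models isometrically along their boundaries. At a vertex of $G^-$ at most one of the three angles is a corner of a hexagon, so the total is at least $\pi/2+2(\pi-1/100)>2\pi$. At a mark that is not a vertex it is at least $3\pi/2+\pi-1/100$. Elsewhere both sides contribute at least $\pi$. Finally, (M1), (M2) and the estimate for hexagons now hold for all paths. So $\ell_X\asymp\ell_G\asymp\ell_m$ on all closed curves.
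\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:npc}]
The current $\mu$ has positive intersection with every nonzero current. By compactness, continuity and density, there is a weighted primitive closed geodesic $t\eta$ with $\frac12i(\mu,\cdot)\le i(t\eta,\cdot)\le2i(\mu,\cdot)$. The image of $\eta$ is a crossing metric $m$ with $\ell_m=i(\eta,\cdot)$. Apply Theorem~\ref{thm:discrete}(2) and scale by $t$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:flat}]
By continuity, the inequalities of Theorem~\ref{thm:main} hold with any measured lamination $\nu$ in place of $c$. Hence $i(\alpha,\nu)+i(\beta,\nu)>0$ for all $\nu\neq0$. Such a pair is the horizontal and vertical pair of a holomorphic quadratic differential \cite{GM}, and (F2) concludes the proof.
\end{proof}

We now read the dichotomy of \cite{BIPP17} from the pair $(\alpha,\beta)$. Let $\Sigma$ be closed. Let $Y\subset\Sigma$ be a connected subsurface with geodesic boundary, other than a pair of pants. Assume that $i(\mu,\de Y)=0$ and that $i(\mu,c)>0$ for every simple closed geodesic $c\subset\mathring Y$. By Theorem~\ref{thm:main}, neither $\alpha$ nor $\beta$ crosses $\de Y$. A subscript $Y$ denotes restriction to the geodesics in $\mathring Y$.

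\begin{prop}\label{prop:dich}
If $i(\alpha_Y,\beta_Y)=0$, then $\mu_Y$ is a minimal measured lamination filling $Y$. Otherwise $i(\mu,c)$ has a positive lower bound over the simple closed geodesics $c\subset\mathring Y$.
\end{prop}

\begin{proof}
In the first case $\nu=\alpha_Y+\beta_Y$ is a measured lamination crossing every simple closed geodesic in $\mathring Y$. So it is minimal and fills $Y$. By Theorem~\ref{thm:main} and continuity, $i(\mu,\nu)=0$. The complementary regions of $\nu$ in $\mathring Y$ contain only countably many complete geodesics, none of them closed, and these carry no mass. Thus $\mu_Y$ is supported on $\nu$.

In the second case, suppose that the infimum is zero. By compactness there is a nonzero measured lamination $\nu$ in $\mathring Y$ that crosses neither $\alpha_Y$ nor $\beta_Y$, and we may take it minimal. If $\nu$ did not fill $Y$, some simple closed geodesic in $\mathring Y$ would cross neither $\alpha$ nor $\beta$, which is impossible. So $\nu$ fills $Y$ and supports both $\alpha_Y$ and $\beta_Y$. This contradicts $i(\alpha_Y,\beta_Y)>0$.
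\end{proof}

\section{An application to the length spectrum compactification}\label{sec:app}

\begin{proof}[Proof of Corollary~\ref{cor:rep}]
Martone and Zhang \cite{MZ} proved that each $L_\rho$ is the intersection function of a current. The space of projective currents is compact and $i$ is continuous, so the same holds for every boundary point, as observed in \cite[\S5]{BIPP17}. Apply Theorems~\ref{thm:main} and~\ref{thm:npc} to this current.
\end{proof}

\end{document}
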